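\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Formal Groups with Prescribed Slopes via Curves}
\author{Claude}
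\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We realize prescribed Newton polygons by Jacobians of smooth curves. In every characteristic, every symmetric polygon occurs once sufficiently many slopes $0$ and $1$ are added. This solves Manin's problem for Jacobians up to multiplicative factors. For each genus $g\geq4$ and all but finitely many primes, every polygon of $p$-rank zero whose stratum has codimension less than $3g-3$ occurs in genus $g$. More generally, this holds whenever codimension and $p$-rank add up to less than $3g-3$. Both results have hyperelliptic counterparts, and the families we obtain have the expected dimension.
\end{abstract}

\section{Introduction}

Over an algebraically closed field of characteristic $p$, a formal group of finite height is determined up to isogeny by its Newton polygon. The polygon of an abelian variety is symmetric, and Manin \cite{Ma} asked whether symmetry is the only restriction. It is, as was shown by Honda and Serre and again by Oort \cite{Oo00}. Moreover, the stratum of a symmetric polygon $\xi\colon[0,2g]\to\mathbb R$ in the moduli space $\cA_g$ of principally polarized abelian varieties has codimension
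\[
c(\xi)=\sum_{x=1}^{g}\lceil\xi(x)\rceil,
\]
see \cite{Oo01}.

For Jacobians of smooth curves the same question is a long-standing open problem, see \cite[Question 1.1]{AP14} and the survey \cite{Pr25}. Since $\cM_g$ has dimension $3g-3$, the problem falls into two parts. If $c(\xi)>3g-3$ and the slopes have large denominators, Oort expects that $\xi$ does not occur \cite[\S8.5]{Oo05}. If $c(\xi)<3g-3$, a dimension count suggests that it does. The count is not a proof, because the intersection of a stratum with the closed Torelli locus could consist entirely of Jacobians of singular curves. This paper is about the second part.

Let us recall what is known. Every $p$-rank occurs \cite{FG}, and for odd $p$ it occurs among hyperelliptic curves \cite{GP}. In genus four all polygons occur; the last cases are due to Achter and Pries \cite{AP14}, to Kudo, Harashita and Senda \cite{KHS}, and to Pries \cite{Pr23}. Adding ordinary slopes, the papers \cite{AP14,Pr23} realize a bounded number of polygons in each genus and every characteristic, all of $p$-rank at least $g-5$. Curves with automorphisms give many further examples, among them some of very large codimension \cite{GV,LMPT,KM,BP}. In these constructions the polygon is dictated by the cover and by the prime.

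Our approach bears some resemblance to the way von Bodecker and Thyssen \cite{BT} obtain a cohomology theory of height three. They reach the formal groups they need through the Torelli image of an explicit family of curves, parametrized by configurations of points on a line. A distinguished differential turns the height conditions into polynomials in the parameters, and what remains is to check that these form a regular sequence. They also show that the height drops by one when the curve degenerates and its Jacobian splits off an elliptic curve. We too check that certain equations form a regular sequence, although we use none of their theorems. Their differential is singled out by an automorphism of the curve. Here a similar role is played by the one-dimensional kernel of a Hasse--Witt matrix, which is available in every genus.

\bigskip

We begin with chains of supersingular elliptic curves: each elliptic curve attached to the chain allows us to raise the polygon past one more lattice point. Write $\cM_g[\xi]$ and $\cH_g[\xi]$ for the loci of smooth, respectively smooth hyperelliptic, curves over $\Fbar$ whose Newton polygon is exactly $\xi$.

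\begin{introthm}\label{A}
Let $p$ be any prime, let $g\geq2$, and let $\xi$ be a symmetric Newton polygon of height $2g$ with $c(\xi)\leq g$.
\begin{itemize}
\item[i)] The locus $\cM_g[\xi]$ is non-empty and has an irreducible component of dimension $3g-3-c(\xi)$.
\item[ii)] If $p$ is odd, then $\cH_g[\xi]$ is non-empty and has an irreducible component of dimension $2g-1-c(\xi)$.
\end{itemize}
\end{introthm}

Adding slopes $0$ and $1$ raises $g$ and leaves $c(\xi)$ unchanged. So if $\mathbb G$ is \emph{any} formal group over $\Fbar$ of dimension $n\geq2$ and height $2n$ with symmetric polygon, then $\mathbb G\times\widehat{\mathbb G}_m^{f}$ is isogenous to the formal group of the Jacobian of a smooth curve, for every $f\geq\lfloor(n-1)^2/4\rfloor$.

\bigskip

For large primes we can solve all the equations at once, and this makes better use of the parameters. The hyperelliptic curves serve as a test case.

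\begin{introthm}\label{B}
Let $g\geq2$. For all but finitely many primes $p$ the following holds. If $\xi$ is a symmetric Newton polygon of height $2g$ and $p$-rank $f$ with
\[
c(\xi)+f<2g-1,
\]
then $\cH_g[\xi]$ is non-empty and has an irreducible component of dimension $2g-1-c(\xi)$.
\end{introthm}

For the main case we replace the chain by a projective line carrying $g$ elliptic tails.

\begin{introthm}\label{C}
Let $g\geq4$. For all but finitely many primes $p$ the following holds. If $\xi$ is a symmetric Newton polygon of height $2g$ and $p$-rank $f$ with
\[
c(\xi)+f<3g-3,
\]
then $\cM_g[\xi]$ is non-empty and has an irreducible component of dimension $3g-3-c(\xi)$.
\end{introthm}

In $p$-rank zero these two theorems cover the whole range in which the dimension count predicts a family of positive dimension. For instance, take the polygons with slopes $d/g$ and $(g-d)/g$, which Oort uses as test cases in \cite[\S8.5]{Oo05}. For $g\geq10$ and large $p$ they occur if $d\leq4$, while for $5\leq d\leq g/2$ their codimension exceeds $3g-3$.

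We do not settle everything below codimension $3g-3$. For $f>0$, Theorem \ref{C} says nothing about the polygons with $3g-3-f\leq c(\xi)<3g-3$. Nor do we determine the excluded primes. They enter through a theorem of Hrushovski \cite{Hr}, which is not needed for Theorem \ref{A}.

\bigskip

Let us describe the mechanism. Near a product of supersingular elliptic curves, $\cA_g$ has a symmetric matrix $T$ as coordinate, and in our families $T=tB$ with $t$ small. To leading order in $t$, the equations of a Newton stratum say that the operator $v\mapsto(Bv)^{(p)}$ has a Jordan chain $\eta_0,\eta_1,\dots$ with $B(\eta_a,\eta_b)=0$, where $(a,b)$ runs through a diagram attached to $\xi$. If these equations form a regular sequence, their solutions persist for $t\neq0$, where the curves are smooth.

Several ingredients are classical. The coordinates $T$ are due to Norman \cite{No}. Reading the polygon off a single relation in the Dieudonn\'e module is Oort's Cayley--Hamilton method \cite{Oo00}. Chains of elliptic curves were used to study $p$-rank strata in \cite{FG,AP08}. The matrix $B$ of Section \ref{SecConf} is the analog of Poincar\'e's asymptotic period matrix, cf.\ \cite[Chapter III]{Fay}.

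\section{Formal groups near a superspecial point}

Throughout, $k=\Fbar$. We write $\Sym_g$ for the space of symmetric $g\times g$ matrices and put $\langle u,v\rangle=\sum u_iv_i$ and $B(u,v)=\langle u,Bv\rangle$. A superscript $(p)$ or $(1/p)$ means that the power is taken in each entry.

\subsection{Newton polygons and diagrams}

A symmetric Newton polygon of height $2g$ is a convex piecewise linear function $\xi$ on $[0,2g]$ with $\xi(0)=0$, slopes in $[0,1]$, integral break points, and $\xi(2g-x)=\xi(x)+g-x$. Its $p$-rank $f$ is the multiplicity of the slope $0$, and we put $n=g-f$.

To a pair $(a,b)$ of non-negative integers we attach the lattice point
\[
(x,y)=(g-a+b,\,b).
\]
The \emph{diagram} $D(\xi)$ is the set of pairs with $0\leq x\leq 2g$ and $y<\xi(x)$. Thus $c(\xi)$ is the number of pairs in $D(\xi)$ with $a\geq b$. The \emph{rectangle} of $(\alpha,\beta)$ is the set of pairs with $a\leq\alpha$ and $b\leq\beta$.

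\begin{lem}\label{diagram}
The diagram $D=D(\xi)$ has the following properties.
\begin{itemize}
\item[i)] It is symmetric and contains the rectangle of each of its elements.
\item[ii)] If $(a,b)\in D$ and $a\geq b\geq1$, then $(a+1,b-1)\in D$.
\item[iii)] We have $(a,0)\in D$ if and only if $a<n$. All pairs in $D$ satisfy $a+b<n$.
\item[iv)] Let $(a,b)$ correspond to a break point with $0<x\leq g$. Then all other pairs in its rectangle lie in $D$. Either $(a,b)=(n,0)$, or $a\geq b\geq1$ and $a+b<n$.
\end{itemize}
\end{lem}

\begin{proof}
The symmetry of $D$ is that of $\xi$. On $D$ we have $y<x/2$, i.e.\ $a+b<g$, so the moves below stay within $0\leq x\leq2g$. Lowering $a$ or $b$ by one moves $(x,y)$ to $(x+1,y)$ or $(x-1,y-1)$. As the slopes lie in $[0,1]$, this gives i). The move in ii) leads to $(x-2,y-1)$, and the slopes on $[0,g]$ are at most $\frac12$. The first claim of iii) is the definition of $f$, and the second then follows from ii).

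In iv), the slope to the right of $x$ is positive and the slope to the left is less than $\frac12$. This gives the first claim. If $y=0$, then $x=f$. Otherwise $y<(x-f)/2$, which means $a+b<n$.
\end{proof}

Put
\[
\Pi_n=\{(a,b):1\leq b\leq a,\ a+b<n\},\qquad I(\xi)=D(\xi)\cap\Pi_n.
\]
By the lemma,
\begin{equation}\label{count}
|I(\xi)|=c(\xi)-n=c(\xi)+f-g.
\end{equation}
The generic curve is ordinary, and for odd $p$ so is the generic hyperelliptic curve \cite{FG,GP}. In proving the theorems we may therefore assume $n\geq1$.

\subsection{Dieudonn\'e modules}

\subsubsection*{Modules of $a$-number one}

Let $K\supset k$ be algebraically closed and let $\DD=W(K)[F,V]$ be the Dieudonn\'e ring. Put
\[
\DD_{\alpha\beta}=\DD/(F^{\alpha+1},V^{\beta+1}).
\]
This is a local ring of finite length. Its elements have unique expansions $\sum[u_{ab}]F^aV^b$ with Teichm\"uller coefficients, indexed by the rectangle of $(\alpha,\beta)$.

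We use the following standard fact, see \cite[\S5]{LNV}. Let $M_0$ be a Dieudonn\'e module of dimension $n$ and height $2n$ on which $F$ and $V$ are topologically nilpotent, and assume that its $a$-number $\dim M_0/(F,V)M_0$ is one. Then $M_0\cong\DD/\DD\Psi$ for an element
\[
\Psi=\sum_{i=0}^{n}a_iF^{n-i}+\sum_{i=1}^{n}b_iV^i,\qquad a_i,b_i\in W(K),\quad a_0,b_n\in W(K)^\times,
\]
and the Newton polygon of $M_0$ is the lower convex hull of the points $(i,v_p(a_i))$ and $(n+i,i+v_p(b_i))$.

\begin{lem}\label{quotients}
Let $M$ be a Dieudonn\'e module of $a$-number at most one with symmetric Newton polygon $\nu$. If $(\alpha,\beta)\in D(\nu)$, then $\DD_{\alpha\beta}$ is a quotient of $M$. If $(\alpha,\beta)$ corresponds to a break point of $\nu$, then it is not.
\end{lem}

\begin{proof}
The summands of slope $0$ and $1$ map trivially to $\DD_{\alpha\beta}$. This settles the ordinary case and otherwise reduces us to the remaining summand $M_0=\DD/\DD\Psi$. Comparing lengths, $\DD_{\alpha\beta}$ is a quotient of $M_0$ if and only if $\Psi$ vanishes in $\DD_{\alpha\beta}$.

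Since $p=FV$, each non-zero term of $\Psi$ is a unit times a monomial $F^aV^b$, and the differences $a-b$ are distinct. So $\Psi$ vanishes in $\DD_{\alpha\beta}$ if and only if none of these exponents $(a,b)$ lies in the rectangle of $(\alpha,\beta)$. By the description of the polygon, the exponents lie outside $D(\nu)$ and include the pairs attached to all break points of $\nu$.
\end{proof}

\subsubsection*{The universal deformation}

Fix a supersingular elliptic curve $E$ over $k$. Its covariant Dieudonn\'e module has a basis $x$, $Vx$ with $(F+V)x=0$, in which the polarization is the standard symplectic form. By Serre--Tate theory and \cite{No}, see also \cite[\S2.2]{Zi}, the universal deformation of $E^g$ with the product polarization has base $k[\![T_{ij}]\!]$, where $T=(T_{ij})$ is symmetric. Its display is
\[
Fx_j=\sum_i[T_{ij}]x_i-y_j,\qquad V^{-1}y_j=x_j.
\]
Hence the Dieudonn\'e module $M_T$ at a geometric point of the base has generators $x=(x_1,\dots,x_g)^{tr}$ and relations
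\begin{equation}\label{relation}
(F+V)x=[T]x.
\end{equation}
Its $a$-number is the corank of $T$. The construction is compatible with products: a product of deformations of $E^h$ and $E^{g-h}$ is classified by the corresponding block diagonal matrix.

\subsection{Leading terms}

Let $\Lambda$ be a power series ring over $k$ and $t$ a non-zero element of its maximal ideal. Let $T=tB$ with $B\in\Sym_g(\Lambda)$, and assume that the minor of $B$ obtained by deleting the first row and column is a unit. At a geometric point $\Lambda\to K$ we consider the operators
\[
Nv=(Bv)^{(p)},\qquad N'v=(Bv)^{(1/p)}
\]
on $K^g$. Their kernels have dimension at most one.

\begin{prop}\label{leading}
There are elements $\varphi_{ab}$ of the perfection of $\Lambda$ such that, at each geometric point, the following holds.
\begin{itemize}
\item[i)] If $t\neq0$, the $\varphi_{ab}$ vanish on the rectangle of $(\alpha,\beta)$ if and only if $\DD_{\alpha\beta}$ is a quotient of $M_T$.
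\item[ii)] If $t=0$, they vanish on this rectangle if and only if $\ker N^{\alpha+1}$ and $\ker N^{\beta+1}$ have dimensions $\alpha+1$ and $\beta+1$ and are orthogonal with respect to $B$.
\end{itemize}
\end{prop}

\begin{proof}
Let $R$ be the perfection of $\Lambda$. We solve all rows of \eqref{relation} except the first by a vector of series $x=\sum[u_{ab}]F^aV^b$ with $u_{ab}\in R[t^{-1}]^g$, normalized by $x_1=1$. That is, we require
\[
[T]x-(F+V)x=e_1\sum[\psi_{ab}]F^aV^b,
\]
where $e_1$ is the first unit vector. The coefficient of $F^aV^b$ gives
\begin{equation}\label{recursion}
tBu_{ab}-\psi_{ab}e_1=u_{a-1,b}^{(p)}+u_{a,b-1}^{(1/p)}+r_{ab}.
\end{equation}
Terms with a negative index are zero, and $r_{ab}$ is the carry in Witt vector addition. It depends only on the terms of the equations with indices $(a-j,b-j)$, $j\geq1$. By the assumption on the minor, \eqref{recursion} determines $u_{ab}$ and $\psi_{ab}$ recursively.

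To bound the poles, define exponents in $\ZZ[1/p]$ by
\[
w(0,0)=0,\qquad w(0,b)=1+\tfrac1p\,w(0,b-1),\qquad w(a,b)=1+p\,w(a-1,b).
\]
They increase strictly in both arguments. For $a,b\geq1$ we have $w(a-1,b)\geq1$, and hence
\begin{equation}\label{gap}
\tfrac1p\,w(a,b-1)=\tfrac1p+w(a-1,b-1)<p\,w(a-1,b)=w(a,b)-1.
\end{equation}
We claim that
\[
\gamma_{ab}=t^{w(a,b)}u_{ab}\qquad\text{and}\qquad\varphi_{ab}=t^{w(a,b)-1}\psi_{ab}
\]
have entries in $R$. By induction, the terms producing the carry lie in the additive group $[t^{1-w(a-1,b-1)}]W(R)$. So $r_{ab}$ has entries in $t^{1-w(a-1,b-1)}R$. Multiplying \eqref{recursion} by $t^{w(a,b)-1}$ now proves the claim. Together with \eqref{gap}, it also shows that for $t=0$ the recursion becomes
\begin{equation}\label{reduced}
B\gamma_{ab}-\varphi_{ab}e_1=
\begin{cases}
0&a=b=0,\\
\gamma_{0,b-1}^{(1/p)}&a=0<b,\\
\gamma_{a-1,b}^{(p)}&a>0.
\end{cases}
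\end{equation}

i) If the $\psi_{ab}$ vanish on the rectangle, then $x$ defines a surjection $M_T\to\DD_{\alpha\beta}$. Conversely, a surjection is a solution of \eqref{relation} in $\DD_{\alpha\beta}$ with non-zero constant term. This term lies in $\ker T$, so its first entry is non-zero and $x_1$ is a unit. After multiplying by $x_1^{-1}$ on the right, the solution must be the one given by the recursion. Hence the $\psi_{ab}$ vanish on the rectangle.

ii) The perfect sesquilinear pairing $\{u,v\}=\langle u^{(p)},v\rangle$ satisfies
\begin{equation}\label{adjoint}
\{u,Nv\}=B(u,v)^p=\{N'u,v\}^p.
\end{equation}
Thus $\im N'^{j}$ is the annihilator of $\ker N^j$, and $N^j$ and $N'^j$ have the same rank. If $\dim\ker N^{j+1}=j+1$, then $N$ maps $\ker N^{i+1}$ onto $\ker N^i$ for all $i\leq j$, and likewise for $N'$. Given the two dimension conditions, orthogonality is therefore equivalent to
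\begin{equation}\label{inclusion}
\ker N^{\beta+1}\subset\im N'^{\alpha}.
\end{equation}

Suppose that the $\varphi_{ab}$ vanish on the rectangle. By \eqref{reduced}, the $\gamma_{0b}$ form a Jordan chain for $N$, the $\gamma_{a0}$ form one for $N'$, and $\gamma_{0b}=N'^\alpha\gamma_{\alpha b}$. This gives the dimension conditions and \eqref{inclusion}.

For the converse, the condition passes to smaller rectangles, so by induction only $\varphi_{\alpha\beta}$ is in question. We have $\varphi_{00}=0$ because $B$ is singular. In the other cases it suffices that the right-hand side of \eqref{reduced} lies in $\im B$, since a preimage can be normalized by subtracting a multiple of $\gamma_{00}$. If $\alpha=0$, then $\gamma_{0,\beta-1}\in\ker N^\beta\subset\im N$, as required. If $\alpha>0$, then $N'^{\alpha-1}\gamma_{\alpha-1,\beta}=\gamma_{0\beta}$ lies in $\im N'^\alpha$. Hence $\gamma_{\alpha-1,\beta}$ lies in $\im N'+\ker N'^{\alpha-1}=\im N'$.
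\end{proof}

Half of these equations suffice.

\begin{cor}\label{half}
Let $\Sigma\subset\Spec\Lambda$ be the zero set of the $c(\xi)$ elements $\varphi_{ab}$ with $(a,b)\in D(\xi)$ and $a\geq b$. Then $\varphi_{ab}$ vanishes on $\Sigma$ for all $(a,b)\in D(\xi)$. A point with $t\neq0$ lies in $\Sigma$ if and only if its Newton polygon $\nu$ satisfies $\nu\geq\xi$ pointwise.
\end{cor}

\begin{proof}
Let $t\neq0$. By Lemma \ref{quotients}, the $\varphi_{ab}$ vanish on $D(\nu)$, and this set contains $D(\xi)$ if $\nu\geq\xi$. If $\nu\not\geq\xi$, then some break point of $\nu$ lies strictly below $\xi$, and by symmetry we may take $x\leq g$. Its pair $(a,b)$ lies in $D(\xi)$ and has $a\geq b$. The rest of its rectangle lies in $D(\nu)$, so Lemma \ref{quotients} forces $\varphi_{ab}\neq0$.

For $t=0$, the first claim follows by induction on $a+b$, since the condition in Proposition \ref{leading} ii) is symmetric in $\alpha$ and $\beta$.
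\end{proof}

\subsection{A regularity criterion}

Let $P$ be a smooth variety over $k$ with a morphism $B\colon P\to\Sym_g$. Let $1\leq n\leq g$ and $I\subset\Pi_n$. We consider the following system in the unknowns $v\in P$ and $\eta_0,\dots,\eta_{n-1}\in\Aff^g$, where $B=B(v)$ and $\eta_{-1}=0$:
\begin{equation}\label{system}
B\eta_a=\eta_{a-1}^{(1/p)}\quad(0\leq a<n),\qquad B(\eta_a,\eta_b)=0\quad((a,b)\in I).
\end{equation}
Only the underlying closed set matters, so the $p$-th roots are harmless. This set has dimension at least $\dim P-|I|$ at each of its points.

\begin{df}
A solution of \eqref{system} over $k$ is called \emph{regular of type $(n,I)$} if
\begin{itemize}
\item[(a)] $B$ has rank $g-1$ and $\langle\eta_0,\eta_{n-1}^{(1/p)}\rangle\neq0$,
\item[(b)] $B(\eta_a,\eta_b)\neq0$ for all $(a,b)\in\Pi_n\setminus I$,
\item[(c)] the set of solutions has dimension $\dim P-|I|$ at this point.
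\end{itemize}
\end{df}

Since $\im B=\eta_0^\perp$, the inequality in (a) says that the Jordan chain $\eta_0,\dots,\eta_{n-1}$ of $N$ cannot be prolonged.

\begin{df}
Let $\cM$ be $\cM_g$ or $\cH_g$. We call $(P,B)$ a \emph{model} for $\cM$ if, for each $v\in P(k)$, there is a curve of compact type over $\Lambda=\widehat{\mathcal O}_{P,v}[\![\tau]\!]$ with the following properties.
\begin{itemize}
\item[(a)] Its Jacobian is a deformation of $E^g$ with matrix $T=t\widetilde B$, where $t$ is a positive power of $\tau$ and $\widetilde B\equiv B \bmod\tau$.
\item[(b)] It is smooth over $\Lambda[\tau^{-1}]$ and defines a flat morphism from $\Spec\Lambda[\tau^{-1}]$ to $\cM$.
\end{itemize}
\end{df}

\begin{thm}\label{criterion}
Let $\xi$ be a symmetric Newton polygon of height $2g$ and $p$-rank $g-n$. If a model for $\cM$ has a regular solution of type $(n,I(\xi))$, then $\cM[\xi]$ is non-empty and has an irreducible component of codimension $c(\xi)$ in $\cM$.
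\end{thm}

\begin{proof}
Let $(v,\eta)$ be the solution and put $c=c(\xi)$. The adjugate of $B(v)$ is a non-zero multiple of $\eta_0\eta_0^{tr}$. After renumbering the coordinates, Proposition \ref{leading} therefore applies to $\widetilde B$. Let $\Sigma$ be as in Corollary \ref{half}.

The recursion \eqref{reduced} makes sense on a neighborhood of $v$ in $P$. There its equations for $D(\xi)$ cut out a closed set $Y$, whose completion at $v$ is $\Sigma\cap\{\tau=0\}$. By Proposition \ref{leading} ii), $Y$ consists of the points over which \eqref{system} has a solution with $\eta_0\neq0$. These solutions correspond to the vectors $\eta_{n-1}\in\ker N^n\setminus\ker N^{n-1}$. Up to a homeomorphism they form an open subset of a vector bundle of rank $n$ over $Y$. By \eqref{count}, the dimension of $Y$ at $v$ is
\[
\dim P-|I(\xi)|-n=\dim P-c.
\]

On the other hand, $\Sigma$ is defined by $c$ equations in a regular local ring of dimension $\dim P+1$. So each of its components has codimension exactly $c$, and none lies in $\{\tau=0\}$. Let $\nu\geq\xi$ be the polygon at the generic point of one of them.

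Suppose that $\nu\neq\xi$. By convexity and symmetry, some break point of $\xi$ with $x\leq g$ lies strictly below $\nu$. The corresponding $\varphi_{ab}$ then vanishes on the component, hence at the closed point. By Lemma \ref{diagram} iv), the same holds on the whole rectangle of $(a,b)$. Proposition \ref{leading} ii) now shows that either the chain $\eta$ can be prolonged, or $(a,b)\in\Pi_n\setminus I(\xi)$ and $B(\eta_a,\eta_b)=0$. Both contradict regularity, so $\nu=\xi$.

Finally, a flat morphism sends a generic point of the preimage of a closed set to a generic point of that set, and the two have the same codimension.
\end{proof}

\subsection{Large primes}

For large $p$, one may treat $\eta_a$ and $\eta_a^{(1/p)}$ as independent unknowns. This rests on the following consequence of Hrushovski's twisted Lang--Weil estimate \cite[Theorem 1.1]{Hr}, whose constants do not depend on the characteristic.

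\begin{thm}[Hrushovski]\label{hrushovski}
Let $\Gamma$ be a geometrically irreducible variety over $\QQ$ with two dominant morphisms $\pi_1,\pi_2\colon\Gamma\to\Aff^d$, and spread these data out over a non-empty open subset of $\Spec\ZZ$. Then, for all but finitely many $p$, there is a point $\gamma\in\Gamma(\Fbar)$ with $\pi_1(\gamma)=\pi_2(\gamma)^{(p)}$.
\end{thm}

In what follows, $L$ denotes an extension field of $\QQ$ in which $\QQ$ is algebraically closed. With $L$, the field $L(\!(\eps)\!)$ has this property too.

\begin{prop}\label{large}
Let $P$ be a smooth geometrically irreducible variety over $\QQ$ with a morphism $B\colon P\to\Sym_g$. Suppose there are a point $v\in P(L)$ and linearly independent vectors $\eta_0,\dots,\eta_{n-1}\in L^g$ such that
\begin{itemize}
\item[i)] $\ker B(v)=L\eta_0$, and $B(v)(\eta_a,\eta_b)=0$ for $(a,b)\in I$;
\item[ii)] the linear map
\[
X\mapsto\big(X\eta_0,\ (X(\eta_a,\eta_b))_{(a,b)\in I}\big)\in L^g\oplus L^I
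\]
is surjective on the space of matrices $dB(T_vP)$.
\end{itemize}
Then, for all but finitely many $p$, the reduction of $(P,B)$ has a regular solution of type $(n,I)$.
\end{prop}

\begin{proof}
Consider the scheme of tuples $(v,\eta_0,\dots,\eta_{n-1},\zeta)$, with $\zeta\in\Aff^g$ arbitrary, such that $B\eta_0=0$ and $B(\eta_a,\eta_b)=0$ for $(a,b)\in I$. It has two morphisms to $\Aff^{ng}$,
\[
\pi_1=(\eta_0,\dots,\eta_{n-1}),\qquad\pi_2=(B\eta_1,\dots,B\eta_{n-1},\zeta).
\]
By ii), $\pi_1$ is smooth of relative dimension $\dim P-|I|$ at the given point, for any choice of $\zeta\in L^g$. Let $\Gamma$ be the connected component, through this point, of the smooth locus of $\pi_1$. It is smooth and has an $L$-point, hence it is geometrically irreducible.

We check that $d\pi_2$ is surjective at the same point. Put $\rho_0=0$ and prescribe vectors $\rho_1,\dots,\rho_{n-1}$. We need a tangent vector $(X,\dot\eta)$ with $X\eta_a+B\dot\eta_a=\rho_a$ for all $a$. Since $\im B=\eta_0^\perp$, suitable $\dot\eta_a$ exist if and only if
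\[
X(\eta_0,\eta_a)=\langle\eta_0,\rho_a\rangle\qquad(0\leq a<n).
\]
The remaining tangent equations then read
\[
X(\eta_a,\eta_b)=\langle\rho_a,\eta_b\rangle+\langle\rho_b,\eta_a\rangle\qquad((a,b)\in I).
\]
By ii) and the independence of the $\eta_a$, these conditions can be met. So $\pi_2$ is dominant as well.

The form $B(v)$ is non-degenerate modulo $\eta_0$. Therefore, with $v$ and $\eta_0$ fixed, the map sending $(\eta_1,\dots,\eta_{n-1})$ to its Gram matrix is a submersion at our point. Consequently, $B(\eta_a,\eta_b)$ does not vanish identically on $\Gamma$ for $(a,b)\in\Pi_n\setminus I$. Shrink $\Gamma$ so that these functions and $\langle\eta_0,\zeta\rangle$ are invertible and $B$ has rank $g-1$. Then spread out, keeping these properties and the smoothness of $\pi_1$.

For almost all $p$, Theorem \ref{hrushovski} yields a point with $\pi_1=\pi_2^{(p)}$. This is a solution of \eqref{system} satisfying (a) and (b), with $\zeta=\eta_{n-1}^{(1/p)}$. Frobenius has differential zero, so the tangent space of the scheme $\{\pi_1=\pi_2^{(p)}\}$ is $\ker d\pi_1$. This gives (c).
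\end{proof}

\section{Newton Polygons via Hyperelliptic Curves}

\subsection{Chains of Elliptic Curves}

\subsubsection*{Smoothing a Node}

Consider a deformation of a curve of compact type with Jacobian $E^g$, and let $q$ be the smoothing parameter of a node. We use two facts.

First, the Jacobian is a product along $q=0$. So $q$ divides $T_{ij}$ whenever the node separates the $i$-th from the $j$-th elliptic component.

Second, for two copies of $E$ meeting in a single node,
\begin{equation}\label{genus two}
T_{12}=(\text{unit})\cdot q.
\end{equation}
Indeed, over $\ZZ$ the Torelli morphism from genus two curves of compact type to the smooth stack $\cA_2$ is representable, separated, quasi-finite and birational. By Zariski's main theorem it is an open immersion, and it identifies the divisor $q=0$ with the divisor $T_{12}=0$ of products.

\subsubsection*{Jacobi Matrices}

Let $J_g\subset\Sym_g$ be the variety of \emph{Jacobi matrices}, i.e.\ of matrices with $B_{i,i+1}\neq0$ for all $i$ and $B_{ij}=0$ for $|i-j|\geq2$. It has dimension $2g-1$. A vector in the kernel of a Jacobi matrix is determined by its last entry. In particular, the rank is at least $g-1$.

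\begin{prop}\label{chains}
Let $g\geq2$. Then $J_g\times\Aff^{g-2}$, with the projection to $J_g$, is a model for $\cM_g$. If $p$ is odd, $J_g$ is a model for $\cH_g$.
\end{prop}

\begin{proof}
Take a chain of $g$ copies of $E$, and let $q_1,\dots,q_{g-1}$ be the smoothing parameters in its universal deformation. For $i<j$, the entry $T_{ij}$ is divisible by $q_i\cdots q_{j-1}$. Restricting to the locus where only the $i$-th node is smoothed, \eqref{genus two} shows that $T_{i,i+1}/q_i$ is a unit. On the locus where no node is smoothed, $T_{ii}$ is the deformation parameter of the $i$-th component. So the $T_{ii}$ and the $T_{i,i+1}$, together with $g-2$ parameters for the positions of the nodes, are coordinates of the deformation ring $S$.

Substitute $T_{ij}=\tau B_{ij}$ for $|i-j|\leq1$. All other entries of $T$ become divisible by $\tau^2$, and all nodes are smoothed for $\tau\neq0$. The ring $\Lambda$ is a completion of $S[\tau,B_{ij}]/(T_{ij}-\tau B_{ij})$, and inverting $\tau$ turns the latter into $S[\tau^{\pm1}]$. This gives flatness.

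For odd $p$, place the nodes at $2$-torsion points. The involution $-1$ of the components then makes the chain a stable hyperelliptic curve. It acts on $S$, fixing the $T_{ij}$ and reversing the $g-2$ remaining directions. Its fixed locus is the base of the universal hyperelliptic deformation and has coordinates $T_{ii}$, $T_{i,i+1}$. Now argue as before.
\end{proof}

\subsection{Raising the Polygon}

We construct regular solutions in $J_g$ by adding one row and column at a time. Put
\[
\theta(a,b)=p^{-a}+p^{-b}.
\]
This function is injective on pairs with $a\geq b$, and it is at most $1$ on $\Pi_n$.

\begin{prop}\label{raise}
Suppose that $J_g$ has a regular solution of type $(n,I)$. Then $J_{g+1}$ has a regular solution
\begin{itemize}
\item[i)] of type $(n,I)$;
\item[ii)] of type $(n,I\cup\{(\alpha,\beta)\})$, if $(\alpha,\beta)\in\Pi_n$ and $\theta(\alpha,\beta)<\theta(a,b)$ for all $(a,b)\in I$;
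\item[iii)] of type $(n+1,\emptyset)$, if $n=g$ and $I=\emptyset$.
\end{itemize}
\end{prop}

\begin{proof}
In the three cases put $\theta=0$, $\theta=\theta(\alpha,\beta)$ and $\theta=\theta(n,0)$, respectively, and let $\delta=\theta/(p+1)$. With new unknowns $\eps,u,y_0,\dots,y_{n-1}$ we set
\[
B'=\begin{pmatrix}B&\eps^{1-\delta}e_g\\ \eps^{1-\delta}e_g^{tr}&\eps^{(p-1)\delta}u\end{pmatrix},\qquad
\eta'_a=\begin{pmatrix}\eta_a\\ \eps^{p^{-a}-p\delta}y_a\end{pmatrix}.
\]
The exponents are rational, and a suitable root of $\eps$ is understood to be the coordinate. For $\eps u\neq0$ this is a finite flat change of variables, so it preserves local dimensions.

Put $y_{-1}=0$ and write $\eta_{a,g}$ for the last entry of $\eta_a$. The equations $B'\eta'_a=\eta'^{(1/p)}_{a-1}$ become
\begin{align}
B\eta_a+\eps^{\theta(a,0)-\theta}y_ae_g&=\eta_{a-1}^{(1/p)},\label{old rows}\\
\eps^{1-p^{-a}}\eta_{a,g}+uy_a&=y_{a-1}^{1/p}.\label{new row}
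\end{align}
In all three cases $\theta(a,0)>\theta$ for $a<n$. We also have
\begin{align}
B'(\eta'_a,\eta'_b)&=B(\eta_a,\eta_b)+\eps^{\theta(a,b)-\theta}uy_ay_b+\cdots,\label{new form}\\
\langle\eta'_0,\eta'^{(1/p)}_{n-1}\rangle&=\langle\eta_0,\eta_{n-1}^{(1/p)}\rangle+\eps^{\theta(n,0)-\theta}y_0y_{n-1}^{1/p},\label{new end}
\end{align}
where the dots stand for two terms with positive powers of $\eps$.

Impose \eqref{old rows}, \eqref{new row}, and the vanishing of \eqref{new form} on $I$. In case ii) also impose the vanishing of \eqref{new form} for $(\alpha,\beta)$, and in case iii) that of \eqref{new end}. None of these equations involves a negative power of $\eps$. Let $Z$ be their set of solutions with $u\neq0$.

For $\eps=0$ we recover the system \eqref{system} for $(B,\eta)$. Since $\eta_{0,g}\neq0$, the equations \eqref{new row} give the non-zero values
\[
y_a=(-\eta_{0,g})^{p^{-a}}u^{-(1+p^{-1}+\dots+p^{-a})}.
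\]
The additional equation in cases ii) and iii) then prescribes a negative power of $u$. By regularity, the prescribed value is non-zero near the given solution. So there it has a finite, non-zero number of solutions $u\neq0$. Choose a point of $Z\cap\{\eps=0\}$ over the given solution. At this point, $Z\cap\{\eps=0\}$ has dimension $2g-|I|$ in case i), and $2g-1-|I|$ in the other two cases.

Counting equations, every component of $Z$ has dimension at least one more than this. Hence the components through our point have dimension exactly one more, and they are not contained in $\{\eps=0\}$. Take a general point of one of them. There \eqref{new form} is non-zero for every pair with $1\leq b\leq a<n$ and $\theta(a,b)<\theta$, since it has a pole along $\eps=0$. It is also non-zero for $(a,b)\in\Pi_n\setminus I$ with $\theta(a,b)>\theta$, since it is non-zero at the chosen point. In cases i) and ii) the same holds for \eqref{new end}. This proves i) and ii).

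In case iii), the vanishing of \eqref{new end} allows us to prolong the chain by a vector $\eta'_n$, which depends on one further parameter. The dimension becomes $2g+1$, as required. The chain now spans $k^{g+1}$, so it cannot be prolonged again. Finally, all $(a,b)\in\Pi_{n+1}$ satisfy $a<n$ and $\theta(a,b)\leq1<\theta$, which gives condition (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In $J_1$, the pair $B=0$, $\eta_0=1$ is a regular solution of type $(1,\emptyset)$. Part iii) of the proposition leads to a regular solution of type $(n,\emptyset)$ in $J_n$. Add the elements of $I(\xi)$ in order of decreasing $\theta$, using part ii). By \eqref{count}, this gives a regular solution of type $(n,I(\xi))$ in $J_{c(\xi)}$. Part i) gives one in $J_g$ for every $g\geq c(\xi)$. It remains regular in $J_g\times\Aff^{g-2}$. Now apply Proposition \ref{chains} and Theorem \ref{criterion}.
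\end{proof}

\begin{cor}
In every characteristic, every symmetric Newton polygon of height $2g\geq4$ and $p$-rank at least $g+1-2\sqrt g$ is the polygon of a smooth curve over $\Fbar$. For odd $p$ the curve may be taken hyperelliptic.
\end{cor}

\begin{proof}
We have $c(\xi)\leq\sum_{x=1}^n\lceil x/2\rceil=\lfloor(n+1)^2/4\rfloor\leq g$.
\end{proof}

\subsection{Hyperelliptic Curves at Large Primes}

Let $\mathbf 1=(1,\dots,1)^{tr}$. A symmetric matrix with $B\mathbf 1=0$ is determined by its off-diagonal entries, and
\begin{equation}\label{laplace}
B(u,v)=-\sum_{i<j}B_{ij}(u_i-u_j)(v_i-v_j).
\end{equation}
We shall apply Proposition \ref{large} with $\eta_0=\mathbf 1$. In our models the diagonal entries of $B$ are free parameters, so $X\eta_0$ can be prescribed arbitrarily. It then suffices to show that the forms $X(\eta_a,\eta_b)$, $(a,b)\in I$, are independent on the tangent vectors with $X\mathbf 1=0$.

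\begin{proof}[Proof of Theorem \ref{B}]
Let $I=I(\xi)$. By \eqref{count}, the hypothesis says that $|I|\leq g-2$. Consider the map
\[
\mu\colon\QQ^{n-1}\to\QQ^I,\qquad(y_1,\dots,y_{n-1})\mapsto(y_ay_b)_{(a,b)\in I}.
\]
Its image spans $\QQ^I$. Choose general points $R_1,\dots,R_{g-1}\in\QQ^{n-1}$. They span $\QQ^{n-1}$, and any $|I|$ of the vectors $\mu(R_i)$ form a basis of $\QQ^I$. As $g-1>|I|$, there is a relation $\sum c_i\mu(R_i)=0$ with all $c_i\neq0$.

Let $B$ be the Jacobi matrix with $B_{i,i+1}=c_i$ and $B\mathbf 1=0$. Choose $\eta_1,\dots,\eta_{n-1}$ such that the successive differences of $\eta_a$ are the $a$-th coordinates of the $R_i$. By \eqref{laplace}, all hypotheses of Proposition \ref{large} hold for $P=J_g$ and $L=\QQ$. Proposition \ref{chains} and Theorem \ref{criterion} finish the proof, since there are only finitely many polygons of height $2g$.
\end{proof}

\section{Newton Polygons via Configurations of Points}\label{SecConf}

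\subsection{A Line with Elliptic Tails}

Let $P_g$ be the variety of tuples $(x_i,z_i,d_i)_{1\leq i\leq g}$ in which the $x_i$ are non-zero and the $z_i$ are distinct. Define $B\colon P_g\to\Sym_g$ by
\[
B_{ii}=d_i,\qquad B_{ij}=\frac{x_ix_j}{(z_i-z_j)^2}\quad(i\neq j).
\]

\begin{prop}\label{tails}
For $g\geq3$, the pair $(P_g,B)$ is a model for $\cM_g$.
\end{prop}

\begin{proof}
Given a point of $P_g$, attach a copy of $E$ to $\PP^1$ at each of the points $z_i$. Fix the coordinate $z$ on $\PP^1$ by marking three further points. The deformation ring $S$ of this pointed curve is formally smooth over that of the unpointed curve. It has as coordinates the smoothing parameters $s_i$, the entries $T_{ii}$, and the displacements of the $z_i$. Let $\mathfrak a\subset S$ be the ideal generated by all $s_i$ and $T_{ii}$. Fix a local parameter $u$ at the origin of $E$, and let $u_i$ be its copy on the $i$-th tail. We normalize $s_i$ so that the $i$-th node has equation $(z-z_i)u_i=s_i$, for suitable lifts of these two functions from $S/\mathfrak a$ to $S$.

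For $i<j$, the entry $T_{ij}$ is divisible by $s_is_j$. To compute the quotient modulo $\mathfrak a$, we may leave all other nodes unsmoothed and discard the other tails. What remains is a semistable curve of genus two. Put $\zeta=(z-z_i)/(z-z_j)$. To leading order, its two nodes have equations
\[
\zeta u_i=\frac{s_i}{z_i-z_j},\qquad\zeta^{-1}u_j=\frac{s_j}{z_j-z_i}.
\]
Contracting the rational component multiplies these equations. By \eqref{genus two},
\[
\frac{T_{ij}}{s_is_j}\equiv\frac{\kappa}{(z_i-z_j)^2}\mod\mathfrak a,
\]
where $\kappa\in k^\times$ depends only on $E$, on $u$, and on the chosen basis of the Dieudonn\'e module.

Substitute $s_i=\tau x_i/\sqrt\kappa$ and $T_{ii}=\tau^2d_i$. Then $T=\tau^2\widetilde B$ with $\widetilde B\equiv B\bmod\tau$. Smoothness and flatness for $\tau\neq0$ follow as in Proposition \ref{chains}.
\end{proof}

\subsection{Maximal Rank}

It remains to verify the hypotheses of Proposition \ref{large} for $P_g$. From now on we work in characteristic zero. Fix $g\geq4$ and $I=I(\xi)$ with
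\[
|I|\leq2g-4.
\]
By \eqref{count}, this is the hypothesis of Theorem \ref{C}.

\subsubsection*{Admissible Configurations}

Let $m$ be the largest index occurring in $I$, with $m=0$ if $I$ is empty. Let $\cQ$ be the space of quadratic forms in $y_1,\dots,y_m$ spanned by the monomials $y_ay_b$, $(a,b)\in I$. Let $s$ be the largest value of $a+b$ among the pairs in $I$ with $b\geq2$, with $s=3$ if there are none, and put $m_0=\min(m,s-1)$. Lemma \ref{diagram} gives
\[
m\leq g-2,\qquad s\leq g-1,\qquad y_1y_a\in\cQ\quad(1\leq a\leq m).
\]
For $a>m_0$, the only monomial of $\cQ$ involving $y_a$ is $y_1y_a$.

A \emph{configuration of size $h$} over $L$ consists of weights $x_i\in L^\times$, distinct elements $z_i\in L$, and points $Q_i\in L^m$, for $1\leq i\leq h$. Let $B$ be the $h\times h$ matrix with off-diagonal entries $x_ix_j/(z_i-z_j)^2$ and $B\mathbf 1=0$. Let $\eta_a\in L^h$ be the vector of $a$-th coordinates of the $Q_i$. For $q\in\cQ$ put
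\[
\Phi_q=\sum_{i<j}B_{ij}\,q(Q_i-Q_j),
\]
so that $\Phi_{y_ay_b}=-B(\eta_a,\eta_b)$ by \eqref{laplace}.

Let $U\subset L^m$ be the span of the differences $Q_i-Q_j$, and let $U^\perp$ be the space of linear forms vanishing on it. We call the configuration \emph{admissible} if $B$ has rank $h-1$, the forms $y_1,\dots,y_{m_0}$ are independent on $U$, and $\Phi_q=0$ for all $q\in\cQ$. Its \emph{defect space} is
\[
\mathcal K=\Big\{q\in\cQ:\frac{\partial\Phi_q}{\partial x_i}=\frac{\partial\Phi_q}{\partial z_i}=0\text{ for all }i\Big\}.
\]
It contains $y_1U^\perp$. Our aim is an admissible configuration of size $g$ with $\mathcal K=0$ and $U^\perp=0$.

The next lemma lets us restore the equations $\Phi_q=0$ after a small perturbation.

\begin{lem}\label{submersion}
Let $B$ be any symmetric matrix with kernel $L\mathbf 1$, and let $y_1,\dots,y_{m_0}$ be independent on $U$. Then the map $(Q_i)\mapsto(\Phi_{y_ay_b})_{(a,b)\in I}$ is a submersion at the given point.
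\end{lem}

\begin{proof}
Suppose that $\Phi_q$ has zero differential. Since $\ker B=L\mathbf 1$, all partial derivatives $\partial q/\partial y_a$ lie in $U^\perp$. For $a>m_0$ this derivative is a multiple of $y_1$, hence zero. So $q$ involves only $y_1,\dots,y_{m_0}$. Then its other derivatives vanish too, and $q=0$.
\end{proof}

\subsubsection*{An Isotropic Flag}

For $s\geq3$, let $I_s$ be the set of pairs $(a,b)\in\Pi_{s+1}$ which either have $b\leq2$ or are equal to $(3,3)$ or $(4,3)$. There are $2s-4$ pairs of the first kind. In particular $|I_s|=2s-2$ for $s\geq7$.

\begin{lem}\label{flag}
There are a non-degenerate diagonal form $A$ on $\QQ^s$ and a basis $\omega_1,\dots,\omega_s$ such that $A(\omega_a,\omega_b)=0$ for $a+b\leq s$, and such that the linear forms $X\mapsto X(\omega_a,\omega_b)$, $(a,b)\in I_s$, are independent on symmetric tridiagonal matrices.
\end{lem}

\begin{proof}
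Identify $\QQ^s$ with the polynomials in $l$ of degree less than $s$, by evaluation at $0,\dots,s-1$. Let $V_j$ be the subspace of degree less than $j$, and put $\Delta u(l)=u(l+1)-u(l)$. Define
\begin{align*}
A(u,v)&=\sum_{l=0}^{s-1}(-1)^l\binom{s-1}{l}u(l)v(l),\\
A_i(u,v)&=\sum_{l=0}^{s-2}(-1)^l\binom{s-2}{l}\,l^i\,\Delta u(l)\,\Delta v(l)\qquad(i=0,1).
\end{align*}
Recall that $\sum_l(-1)^l\binom rl l^j$ is $0$ for $j<r$ and $(-1)^rr!$ for $j=r$. Hence the orthogonal complement of $V_j$ with respect to $A$ is $V_{s-j}$. We take $\omega_1=1$ and $\omega_2=l$. For $s=3$ we complete these to a basis. For $s\geq4$, the rest of the flag amounts to a self-dual flag in the split quadratic space $W=V_{s-2}/V_2$.

Whichever flag we choose, the linear forms with $b\leq2$ vanish on $X$ if and only if
\begin{equation}\label{two rows}
X(1,V_{s-1})=0,\qquad X(l,V_{s-2})=0.
\end{equation}
The first condition says that, after subtracting a multiple of $A$, the form $X$ has $1$ in its kernel. Being tridiagonal, it is then $\sum_l c_l\,\Delta u(l)\Delta v(l)$. The second condition says that $(c_l)$ annihilates the polynomials of degree at most $s-4$. So the solutions of \eqref{two rows} are spanned by $A$, $A_0$, $A_1$. The tridiagonal matrices form a space of dimension $2s-1$, so the $2s-4$ linear forms with $b\leq2$ are independent. This settles $s\leq5$.

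Let $s\geq6$. By \eqref{two rows}, the three forms descend to $W$. For $a+b=s-1$ we have
\[
A(l^a,l^b)=(-1)^{s-1}(s-1)!,\quad A_0(l^a,l^b)=0,\quad A_1(l^a,l^b)=(-1)^sab\,(s-2)!,
\]
while $A_0(l^3,l^{s-3})\neq0$. If $s=6$, it follows that $A_0$ is not a multiple of $A$ on the hyperbolic plane $W$. So it is non-zero on one of the two isotropic lines, and we take $\omega_3$ on that line.

Let $s\geq7$. Evaluating at $(a,b)=(2,s-3)$ and $(3,s-4)$, and then at $(3,s-3)$, we see that $A$, $A_0$, $A_1$ are linearly independent on $W$. Hence $A_0(u,u)/A_1(u,u)$ is a non-constant function on the quadric $A(u,u)=0$ in $\PP(W)$, which is irreducible and rational over $\QQ$. Let $\omega_3$ be a general rational point of this quadric. The differential of the function at $\omega_3$ is non-zero. Up to a factor, it is the linear form
\[
v\mapsto A_0(\omega_3,v)A_1(\omega_3,\omega_3)-A_1(\omega_3,v)A_0(\omega_3,\omega_3)
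\]
on $\omega_3^\perp/\omega_3$. Choose $\omega_4$ outside its kernel. For $s\geq8$ we can take $\omega_4$ isotropic, because a split space of dimension at least two is spanned by isotropic vectors. Complete these vectors to a self-dual flag. By construction, the linear forms for $(3,3)$ and $(4,3)$ are independent on the span of $A_0$ and $A_1$.
\end{proof}

\subsubsection*{A Degenerate Configuration}

\begin{lem}\label{start}
Over $\QQ(\!(\eps)\!)$ there is an admissible configuration of size $s+1$ with
\[
\dim U^\perp\leq m-m_0,\qquad\dim\mathcal K\leq\max(|I|-2s+2,\ m-m_0).
\]
\end{lem}

\begin{proof}
Identify $\QQ^{s+1}/\QQ\mathbf 1$ with $\QQ^s$ by taking successive differences. By \eqref{laplace}, the symmetric matrices that annihilate $\mathbf 1$ and are supported on $|i-j|\leq2$ become exactly the tridiagonal forms on $\QQ^s$.

Put $z_i=\eps^i$ and $x_i=\eps^ix_i'$ with $x_i'\in\QQ^\times$. For $i<j$ we get
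\[
B_{ij}=x_i'x_j'\,\eps^{j-i}(1-\eps^{j-i})^{-2}.
\]
Choose the $x_i'$ so that $\eps^{-1}B$ reduces modulo $\eps$ to the diagonal form $A$ of Lemma \ref{flag}. Modulo $\eps$, let $\eta_a$ be a lift of $\omega_a$ for $a\leq m_0$, and let $\eta_a=0$ for $m_0<a\leq m$. Every pair in $I$ with $a\leq m_0$ has $a+b\leq s$. So the equations $\eps^{-1}\Phi_q=0$ hold modulo $\eps$. By Lemma \ref{submersion} and Hensel's lemma, the points $Q_i$ lift to a solution over $\QQ[\![\eps]\!]$. This configuration is admissible and has $\dim U^\perp\leq m-m_0$.

Next consider a tangent vector $\dot x_i=\lambda_ix_i$, $\dot z_i=\mu_iz_i$. For $i<j$, the quotient $\dot B_{ij}/B_{ij}$ is a linear form in $(\lambda,\mu)$ with coefficients in $\QQ[\![\eps]\!]$, and
\[
\dot B_{ij}/B_{ij}\equiv(\lambda_i-2\mu_i)+\lambda_j\mod\eps.
\]
List the pairs with $j-i\leq2$ as $(1,2),(1,3),(2,3),(2,4),(3,4),\dots$. Each involves one of the independent variables $\lambda_i-2\mu_i$, $\lambda_j$ that has not occurred before. Thus, for any one of these pairs, we can choose $(\lambda,\mu)$ over $\QQ[\![\eps]\!]$ so that $\dot B_{ij}/B_{ij}$ is $1$ there and $0$ at the others. Divide this tangent vector by $B_{ij}$. The entries at distance at least three from the diagonal were divisible by $\eps^3$, so they still vanish modulo $\eps$.

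It follows that every tridiagonal form is the reduction of a tangent vector. By Lemma \ref{flag}, we get $\dim\mathcal K\leq|I|-|I\cap I_s|$. If $(4,3)\in I$, then $s\geq7$, and $I_s\subset I$ by Lemma \ref{diagram} and the definition of $s$. The bound is then $|I|-2s+2$. Otherwise $I\setminus I_s$ consists of the pairs $(a,1)$ with $a>m_0$, and the bound is $m-m_0$.
\end{proof}

\subsubsection*{Adding a Point}

\begin{lem}\label{add}
Given an admissible configuration of size $h$ over $L$, there is one of size $h+1$ over $L(\!(\eps)\!)$ whose invariants $U'$ and $\mathcal K'$ satisfy
\begin{align*}
\dim U'^\perp&\leq\max(\dim U^\perp-1,\ 0),\\
\dim\mathcal K'&\leq\max(\dim\mathcal K-2,\ \dim U^\perp-1,\ 0).
\end{align*}
\end{lem}

\begin{proof}
Add a point with weight $x_0=\eps$ and with general $z_0\in L$ and $Q_0\in L^m$. The $\Phi_q$ are unchanged modulo $\eps$. By Lemma \ref{submersion} we can correct $Q_1,\dots,Q_h$ over $L[\![\eps]\!]$ so that they vanish. Delete the row and column of one of the old points from the new matrix $B$. Modulo $\eps^2$, the determinant of the remaining matrix is a non-zero multiple of $\eps\sum_jx_j/(z_0-z_j)^2$. So the new configuration is admissible, and the first inequality is clear.

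For $q\in\cQ$ put
\[
G_q(z)=\sum_{j=1}^h\frac{x_j\,q(Q_0-Q_j)}{(z-z_j)^2}.
\]
Modulo $\eps$, the derivatives of $\Phi_q$ in the old variables are unchanged, while $\partial\Phi_q/\partial x_0$ and $\eps^{-1}\partial\Phi_q/\partial z_0$ reduce to $G_q(z_0)$ and $G_q'(z_0)$. Therefore
\[
\dim\mathcal K'\leq\dim\{q\in\mathcal K:G_q(z_0)=G_q'(z_0)=0\}.
\]
For a fixed $q\neq0$, the value $G_q(z_0)$ is non-zero for general $(Q_0,z_0)$. This proves the second inequality if $\dim\mathcal K\leq1$ or $\mathcal K=y_1U^\perp$.

In the remaining cases there are $q_1,q_2\in\mathcal K$ such that $q_1/q_2$ is not invariant under translation by $U$. If $U^\perp=0$, any two independent elements will do. Otherwise take $0\neq q_2\in y_1U^\perp$ and $q_1\notin y_1U^\perp$. If $q_1/q_2$ were invariant, so would be $q_1/y_1$. The hyperplane $y_1=0$ is not invariant, so $q_1/y_1$ would have no pole. It would thus lie in $U^\perp$, a contradiction.

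In characteristic zero, a rational function invariant under translation by a vector is invariant under the line it spans. Hence, for general $Q_0$, the values $(q_1/q_2)(Q_0-Q_j)$ are not all equal. Then $G_{q_1}$ and $G_{q_2}$ are linearly independent, and their Wronskian is non-zero at a general point $z_0$. So the dimension drops by two.
\end{proof}

\subsection{Smooth Curves with Prescribed Slopes}

\begin{proof}[Proof of Theorem \ref{C}]
Start with the configuration of Lemma \ref{start} and apply Lemma \ref{add} $j$ times. By induction,
\begin{align*}
\dim U^\perp&\leq\max(m-m_0-j,\ 0),\\
\dim\mathcal K&\leq\max(|I|-2s+2-2j,\ m-m_0-j,\ 0).
\end{align*}
The size is $g$ when $j=g-s-1$. Since $m\leq g-2$ and $|I|\leq2g-4$, both bounds are then zero.

As $U^\perp=0$, the vectors $\eta_0=\mathbf 1,\eta_1,\dots,\eta_m$ are linearly independent. Extend them arbitrarily to independent vectors $\eta_0,\dots,\eta_{n-1}$. Admissibility gives hypothesis i) of Proposition \ref{large} for $P_g$. The vanishing of $\mathcal K$, together with the freedom in the $d_i$, gives hypothesis ii). So for almost all $p$ there is a regular solution of type $(n,I(\xi))$. Proposition \ref{tails} and Theorem \ref{criterion} now apply, and there are only finitely many polygons of height $2g$.
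\end{proof}

\begin{cor}
Let $g\geq10$. For all but finitely many $p$ there are smooth curves of genus $g$ over $\Fbar$ whose slopes are $d/g$ and $(g-d)/g$, for each of $d=2,3,4$. For $d=2$ the curve may be taken hyperelliptic.
\end{cor}

\begin{proof}
The $p$-rank is zero, and the codimension is
\[
\sum_{x=1}^g\Big\lceil\frac{dx}{g}\Big\rceil=\frac{(d+1)g+d-\gcd(d,g)}{2}.
\]
This is less than $3g-3$ for $d\leq4$, and less than $2g-1$ for $d=2$.
\end{proof}

\begin{rmk}
The term $f$ in Theorems \ref{B} and \ref{C} has a single source. To make $\pi_1$ dominant in Proposition \ref{large}, we impose all $g$ equations $B\eta_0=0$ on the parameters, whereas prescribing the $p$-rank costs only $g-f$ of them. We do not know whether the theorems remain true without this term.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AP08} J.~Achter and R.~Pries, \emph{Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008), Art. ID rnn053.

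\bibitem{AP14} J.~Achter and R.~Pries, \emph{Generic Newton polygons for curves of given $p$-rank}, arXiv:1311.5846.

\bibitem{BT} H.~von Bodecker and S.~Thyssen, \emph{Topological automorphic forms via curves}, arXiv preprint, May 2017.

\bibitem{BP} J.~Booher and R.~Pries, \emph{Producing supersingular curves of genus five}, arXiv:2410.20262.

\bibitem{FG} C.~Faber and G.~van der Geer, \emph{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{GV} G.~van der Geer and M.~van der Vlugt, \emph{On the existence of supersingular curves of given genus}, J. Reine Angew. Math. 458 (1995), 53--61.

\bibitem{GP} D.~Glass and R.~Pries, \emph{Hyperelliptic curves with prescribed $p$-torsion}, Manuscripta Math. 117 (2005), 299--317.

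\bibitem{Hr} E.~Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem{KM} J.~Kramer-Miller, \emph{Some unlikely intersections between the Torelli locus and Newton strata in $\cA_g$}, arXiv:2006.04927.

\bibitem{KHS} M.~Kudo, S.~Harashita and H.~Senda, \emph{The existence of supersingular curves of genus 4 in arbitrary characteristic}, arXiv:1903.08095.

\bibitem{LNV} E.~Lau, M.-H.~Nicole and A.~Vasiu, \emph{Stratifications of Newton polygon strata and Traverso's conjectures for $p$-divisible groups}, Ann. of Math. 178 (2013), 789--834.

\bibitem{LMPT} W.~Li, E.~Mantovan, R.~Pries and Y.~Tang, \emph{Newton polygon stratification of the Torelli locus in PEL-type Shimura varieties}, arXiv:1811.00604.

\bibitem{Ma} Yu.~I.~Manin, \emph{The theory of commutative formal groups over fields of finite characteristic}, Russian Math. Surveys 18 (1963), no.~6, 1--83.

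\bibitem{No} P.~Norman, \emph{An algorithm for computing local moduli of abelian varieties}, Ann. of Math. 101 (1975), 499--509.

\bibitem{Oo00} F.~Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. 152 (2000), 183--206.

\bibitem{Oo01} F.~Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001, 417--440.

\bibitem{Oo05} F.~Oort, \emph{Abelian varieties isogenous to a Jacobian}, \S8 of: Problems from the workshop on Automorphisms of Curves (Leiden, 2004), arXiv:math/0411059.

\bibitem{Pr23} R.~Pries, \emph{Some cases of Oort's conjecture about Newton polygons}, arXiv:2306.11080.

\bibitem{Pr25} R.~Pries, \emph{The Torelli locus and Newton polygons}, arXiv:2509.00998.

\bibitem{Zi} T.~Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002), 127--248.

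\end{thebibliography}

\end{document}
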